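\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}\newcommand{\p}{\mathfrak p}
\newcommand{\gk}{\mathfrak k}\newcommand{\gb}{\mathfrak b}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}\newcommand{\bT}{\mathbf T}\newcommand{\sG}{\mathsf G}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
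\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\hgt}{ht}
\newcommand{\Lip}{\mathrm{Lip}}

\title{Quantum unique ergodicity with a rate on semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Hecke--Maass forms equidistribute on every compact irreducible congruence locally symmetric space of noncompact type, with error $O((\log\lambda)^{-1/2+\epsilon})$. For regular spectral parameters in rank $r$, the error is $O((\log\lambda)^{-r/2+\epsilon})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Equidistribution of arithmetic eigenfunctions}

Consider an $L^2$-normalized solution of $(\Delta+\lambda^2)\psi=0$ on a closed Riemannian manifold, with the volume rescaled to be one. For a test function $\varphi$, put
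\[
D_\psi(\varphi)=\int\varphi|\psi|^2-\int\varphi .
\]
In negative curvature, Zelditch \cite{Zel} proved that the root mean square of $D_\psi(\varphi)$ over an eigenbasis up to frequency $\lambda$ is
\begin{equation}\label{zel}
O\big((\log\lambda)^{-1/2}\big).
\end{equation}
The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that $D_\psi(\varphi)\to0$ without any averaging. Its arithmetic form concerns Hecke eigenfunctions on congruence locally symmetric spaces.

Lindenstrauss \cite{Li} proved the arithmetic conjecture for compact surfaces, and Soundararajan \cite{So} completed the proof for the modular surface. Silberman and Venkatesh \cite{SV1,SV2} treated regular spectral parameters on division algebras of prime degree. Shem-Tov and Silberman \cite{SS1} treated products of hyperbolic $2$- and $3$-spaces. Two difficulties have stood in the way of a general theorem.

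The first is the presence of large subgroups. One must show that $\psi$ does not concentrate near an orbit of a subgroup $\bL$, and the usual amplifiers return to such an orbit too often when $\bL$ is large. In his work on the sup-norm problem, Marshall \cite{Ma} isolated the condition under which they succeed, called weak smallness, and proposed quantum unique ergodicity as an application. The condition already fails for $SO(3,1)<SO(4,1)$, and this is the only obstruction on hyperbolic $4$-manifolds \cite{SS2}. De Faveri and Shem-Tov \cite{dFS} overcame it for Pitale lifts, using an explicit Hecke operator with an unusually small restriction to that subgroup. They also announce work in progress with Marshall on general forms in dimension $4$.

The second difficulty is that the measure classification theorems in these proofs give no rate. On the modular surface, Huang \cite{Hu}, Thorner \cite{Th} and Zenz \cite{Ze} recently saved a power of $\log\lambda$; the exponent in \cite{Ze} is $10^{-46}$. Their method rests on $L$-functions and Fourier expansions, which are not available on a general compact quotient.

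\subsection{Statement of results}

Let $\bG/\Q$ be simply connected, $\Q$-almost simple and anisotropic, and assume that $G=\bG(\R)$ is noncompact. Groups over number fields are included by restriction of scalars. Let $\Gamma$ be a congruence subgroup, $K<G$ a maximal compact subgroup, and $\g=\gk+\p$ the Cartan decomposition. We give $X=\Gamma\backslash G$ and $Y=X/K$ their invariant probability measures. A \emph{Hecke eigenfunction} is an $L^2$-normalized eigenfunction of the spherical Hecke algebras at all primes outside a fixed finite set. Implied constants may depend on these data.

\begin{theorem}\label{simplemain}
Let $\psi$ be a Hecke eigenfunction on $Y$ with $(\Delta+\lambda^2)\psi=0$ and $\lambda\ge2$. For every Lipschitz function $\varphi$ on $Y$,
\[
D_\psi(\varphi)\ll_\epsilon(\log\lambda)^{-1/2+\epsilon}\|\varphi\|_{\Lip}.
\]
\end{theorem}

Thus the average bound (\ref{zel}) holds, up to the $\epsilon$, for each individual form. In higher rank more is true.

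\begin{theorem}\label{regular}
Let $r$ be the rank of $Y$. Suppose in addition that $\psi$ is an eigenfunction of all invariant differential operators, and that the direction of the real part of its spectral parameter lies in a fixed compact subset of the open Weyl chamber. Then
\[
D_\psi(\varphi)\ll_\epsilon(\log\lambda)^{-r/2+\epsilon}\|\varphi\|_{\Lip}.
\]
\end{theorem}

Both results come from the following theorem on $X$.

\begin{theorem}\label{main}
Let $f$ be a Hecke eigenfunction on $X$, and put $d\mu=|f|^2dx$. Let $\gb\subset\p$ be an abelian subspace of dimension $r\ge1$. Suppose that for some $d\ge1$ and $T\ge2$,
\begin{equation}\label{invariance}
|\mu(HF)|\le T^{-1}\|H\|\,\|F\|_{C^d}\qquad(H\in\gb,\ F\in C^\infty(X)).
\end{equation}
Then $\mu(\varphi)-\int\varphi\ll_{d,\epsilon}(\log T)^{-r/2+\epsilon}\|\varphi\|_{\Lip}$ for all Lipschitz $\varphi$ on $X$.
\end{theorem}

Large subgroups are handled by a power saving bound which has no smallness hypothesis and assumes nothing at the real place.

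\begin{theorem}\label{NC}
Let $D\ge1$, and let $\Omega\subset G$ be bounded. There is $\delta>0$ such that, for every Hecke eigenfunction $f$, every nonzero polynomial function $\Phi$ on $G$ of degree at most $D$, and every $\varrho>0$,
\[
\int_{\{g\in\Omega\,:\,|\Phi(g)|\le\varrho\|\Phi\|\}}|f|^2\ll_{D,\Omega}\varrho^\delta .
\]
Here $\|\cdot\|$ is any fixed norm on the space of such polynomials.
\end{theorem}

Theorem \ref{simplemain} applies to closed congruence real, complex and quaternionic hyperbolic manifolds of every dimension. It also gives equidistribution in shrinking balls.

\begin{cor}
Suppose that $Y$ is a manifold of dimension $n$, and let $\psi$ be as in Theorem \ref{simplemain}. As $\lambda\to\infty$, we have $\int_B|\psi|^2\sim\vol B$ uniformly over embedded balls $B$ of radius at least $(\log\lambda)^{-1/(2n+2)+\epsilon}$.
\end{cor}

\begin{proof}
If $B$ has radius $\varrho$, bound $1_B$ above and below by functions with Lipschitz constant $1/(\theta\varrho)$ and integral $(1+O(\theta))\vol B$. Apply Theorem \ref{simplemain}, and let $\theta\to0$ slowly.
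\end{proof}

\begin{remark}
For a group that is not simply connected, one obtains equidistribution on each connected component by pulling back to the simply connected cover. We do not treat noncompact quotients. The implied constants are not made effective, as Section \ref{sec:amp} argues by compactness.
\end{remark}

\subsection{Structure of the paper}

Section \ref{sec:main} proves Theorems \ref{simplemain}--\ref{main}, without using measure rigidity. It depends on three ingredients, listed here in logical order.

\begin{itemize}
\item {\bf Constructing an amplifier (\S\ref{sec:amp}):} Given a proper reductive subgroup $L$ of a split $p$-adic group, we find a Hecke operator whose restriction to $L$ kills a prescribed unitary spherical representation. Unlike the amplifiers of \cite{Ma,dFS}, it depends on that representation as well as on $f$.

\item {\bf Non-concentration (\S\ref{sec:NC}):} We deduce Theorem \ref{NC}. The spreading of mass by Hecke operators goes back to \cite{RS,BL,SV2}, and the induction on dimension to \cite{SS1,SS2}. Enlarging the scale until enough split primes appear is an idea of Blomer and Maga \cite{BMa}.

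\item {\bf Expansion (\S\ref{sec:exp}):} A trajectory of $\exp\gb$ traces out an element of $\Gamma$. When the starting point has law $\mu$, Theorem \ref{NC} shows that this element escapes algebraic subgroups. The method of Bourgain and Gamburd \cite{BG} then gives it a spectral gap modulo most primes.
\end{itemize}

\subsection{The significance of the exponent}

Here is an informal account of the argument when $r=1$. The measure $\mu$ is nearly invariant for times up to $R\asymp\log T$. Let $E$ be a set of very small volume that is a union of balls of radius $e^{-s}$. Suppose that the trajectory of $x$ visits $E$ at many well separated times. At each visit few Hecke neighbours of $x$ are in $E$, and between visits the neighbours are shuffled by an expander. So for most primes no neighbour makes all the same visits. A Hecke eigenfunction has very little mass on a set with so few Hecke returns.

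It follows that a $\mu$-typical trajectory spends time at most about $s$ in $E$. We apply this to the set where a Birkhoff sum of length $s$ fails to have square root cancellation, for every dyadic $s$. The outcome is square root cancellation at length $R$, which gives the exponent $1/2$. In rank $r$ the sum has $R^r$ terms. The nearest precedent known to us is the effective $\times a\times b$ theorem of \cite{BLMV}, which also saves a power of a logarithm, but uses Fourier analysis.

\section{Notation}

\subsection{Groups}

Fix an embedding $\bG\subset SL_N$. After shrinking $\Gamma$, we may assume that it is neat and equal to $\bG(\Q)\cap K_f$, where $K_f=\prod K_p\subset SL_N(\widehat\Z)$. By neatness, every subgroup of $\Gamma$ has connected Zariski closure. As $\bG$ is anisotropic, its connected $\Q$-subgroups are reductive and have no nontrivial $\Q$-characters.

We identify $X$ with a bounded Borel fundamental domain $\cF\subset G$. By strong approximation, each element of $\bG(\A)$ is uniquely of the form $\gamma^{-1}gk$ with $\gamma\in\bG(\Q)$, $g\in\cF$ and $k\in K_f$. In particular $X=\bG(\Q)\backslash\bG(\A)/K_f$. Let $B(\varrho)$ be the ball about $1$ for a left-invariant Riemannian metric on $G$, and write $E^\varrho=E\cdot B(\varrho)$ for $E\subset X$.

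\subsection{Hecke algebras}

Consider a split reductive $p$-adic group with hyperspecial subgroup $K_p$, and let $\rho$ be the half sum of its positive roots. For a dominant cocharacter $\lambda$, we call $K_p\lambda(p)K_p/K_p$ a \emph{sphere} of radius $\langle\rho,\lambda\rangle$, and put
\[
\tau_\lambda=p^{-\langle\rho,\lambda\rangle}1_{K_p\lambda(p)K_p}.
\]
These functions form a basis of the spherical Hecke algebra $\cH$. Those of radius at most $\kappa$ span a subspace $\cH^{\le\kappa}$.

A large prime $p$ is \emph{split} if $\bG$ is split over $\Z_p$. Such primes have positive density. For them $\bG(\Q_p)$ is a product of copies of $\sG(\Q_p)$, where $\sG$ is a fixed simply connected simple Chevalley group. We single out one of the copies.

\subsection{Mixing}

We use two known results.

\begin{enumerate}
\item[(M1)] There is $c>0$ such that, for split $p$, averaging over any sphere of positive radius in $\sG(\Q_p)/\sG(\Z_p)$ has norm $O(p^{-c})$ on the mean zero functions in $L^2(X)$ \cite{COU,GMO}.

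\item[(M2)] For each $j$ there are $\delta>0$ and $l$ such that, for $g_1,\dots,g_j$ in the product of the noncompact factors of $G$,
\[
\Big|\int_X\prod_iF_i(xg_i)\,dx-\prod_i\int_XF_i\Big|\ll_j\exp\Big(-\delta\min_{i\ne i'}\dist(g_i,g_{i'})\Big)\prod_i\|F_i\|_{C^l}.
\]
This is \cite[Thm.~1.1]{BEG}. Its spectral gap hypothesis holds by \cite{Cl}.
\end{enumerate}

\subsection{The flow}\label{flow}

In the setting of Theorem \ref{main} we may assume that $T$ is large. Choose an orthonormal basis $H_i$ of $\gb$, and put $a^t=\exp\sum t_iH_i$ for $t\in\Z^r$. We give $\Z^r$ the sup norm. Let $R=c_0\log T$ and $\cT=[0,R]^r\cap\Z^r$. If $c_0=c_0(d)>0$ is small, then for $t\in\cT$, $\varrho\ge e^{-R}$ and Borel $E\subset X$,
\begin{equation}\label{transfer}
\mu\{x:xa^t\in E\}\le\mu(E^\varrho)+e^{-R},\qquad\mu(E)\le\mu\{x:xa^t\in E^\varrho\}+e^{-R}.
\end{equation}
To see this, take a smooth function between $1_E$ and $1_{E^\varrho}$, and integrate (\ref{invariance}) along the segment from $0$ to $t$. The error is $T^{-1}e^{O(R)}$.

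Let $x_t\in\cF$ represent $xa^t$. We define $w(t,t')\in\Gamma$, a function of $x$, by
\[
x_ta^{t'-t}=w(t,t')x_{t'}.
\]
Its matrix entries are $\ll e^{O(|t'-t|)}$.

\section{Equidistribution}\label{sec:main}

In Section \ref{lift} we reduce Theorems \ref{simplemain} and \ref{regular} to Theorem \ref{main}. The rest of the section proves Theorem \ref{main}, using Proposition \ref{expansion} and Corollary \ref{pointwise}.

\subsection{The microlocal lift}\label{lift}

We decompose $\psi$ into localized vectors; compare \cite{SV1,NV}. Let $\pi$ be the right regular representation. Take a real $\chi\in C_c^\infty(\p)$ with $\int\chi^2=1$, put $\chi_\lambda(V)=\lambda^{\dim\p/4}\chi(\lambda^{1/2}V)$, and define
\[
v_\xi=\int_\p\chi_\lambda(V)e^{-i\langle\xi,V\rangle}\pi(\exp V)\psi\,dV\qquad(\xi\in\p).
\]
Each $v_\xi$ has the same Hecke eigenvalues as $\psi$. By Plancherel's theorem, $\|v_\xi\|^2d\xi$ is a probability measure, and
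\begin{equation}\label{plancherel}
\int\varphi|\psi|^2=\int_\p\int_X\varphi|v_\xi|^2\,dx\,d\xi+O(\lambda^{-1/2}\|\varphi\|_{\Lip}).
\end{equation}

For $Z=Z_\gk+Z_\p\in\g$, put $N_Z=\pi(Z)-i\langle\xi,Z\rangle$. Under the Fourier transform this corresponds to $\pi(Z)-\partial_{Z_\p}$. For $u\in U(\g)$ we have
\[
(\pi(Z)-\partial_{Z_\p})\,\pi(\exp V)\pi(u)\psi=\pi(\exp V)\,\pi\big([Z_\gk,u]+Z(V)u\big)\psi,
\]
where $Z(V)\in\g$ is smooth in $V$ and $Z(0)=0$. Elliptic regularity gives $\|\pi(u)\psi\|\ll_u\lambda^{\deg u}$. We also have $|V|\ll\lambda^{-1/2}$ on the support of $\chi_\lambda$, and each derivative of $\chi_\lambda$ costs $\lambda^{1/2}$. Induction on $j$ therefore gives
\[
\int_\p\|N_{Z_1}\cdots N_{Z_j}v_\xi\|^2d\xi\ll\lambda^j .
\]

Let $d$ be the largest degree of a basic invariant polynomial on $\g$. Discard a set of $\xi$ of probability $O(\lambda^{-1/2})$. For the others, $f=v_\xi/\|v_\xi\|$ satisfies $\|N_{Z_1}\cdots N_{Z_j}f\|\ll\lambda^{3j/4}$ for $j\le d$. The Casimir equation then forces $|\xi|\sim\lambda$. Hence, if $u$ has degree $j\le d$ and principal symbol $\sigma_u$,
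\begin{equation}\label{symbol}
\|\pi(u)f-\sigma_u(i\xi)f\|\ll_u\lambda^{j-1/4}.
\end{equation}
Suppose that $u$ is central and has $\psi$ as an eigenfunction. Then $\langle[\pi(u),F]f,f\rangle=0$ for all $F\in C^\infty(X)$. The Leibniz rule and (\ref{symbol}) turn this into
\begin{equation}\label{gradient}
\int_X(HF)|f|^2\ll\lambda^{-1/4}\|F\|_{C^d},\qquad H=\nabla\sigma_u(\xi/\lambda).
\end{equation}
For the Casimir element, this is (\ref{invariance}) with $\gb=\R\xi$ and $T\gg\lambda^{1/4}$. Theorem \ref{main} and (\ref{plancherel}) now give Theorem \ref{simplemain}.

In Theorem \ref{regular}, every central $u$ is allowed. By (\ref{symbol}), the basic invariants of $\xi/\lambda$ agree with those of the normalized spectral parameter up to $o(1)$. So $\xi/\lambda$ lies in a fixed compact set of regular elements of $\p$. The gradients of the basic invariants at a semisimple element span the centre of its centralizer in $\g_\C$. This centre contains the maximal abelian subspace $\gb\subset\p$ through $\xi$. Thus (\ref{gradient}) holds uniformly for unit vectors $H\in\gb$, and Theorem \ref{regular} follows in the same way.

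\subsection{Hecke edges}

From now on we use the notation of Section \ref{flow}. Our aim is the following bound for the time spent in a small set.

\begin{prop}\label{returns}
There are $A,C>0$ with the following property. If $A\log R\le s\le R$, $\varrho=e^{-s}$, and $E\subset X$ is a Borel set with $\vol E^{2\varrho}\le R^{-A}$, then
\[
\sum_{t\in\cT}\mu\{x:xa^t\in E\}\ll s^r(\log R)^C .
\]
\end{prop}

Put $P=R^A$, where $A\ge3$ will be chosen last. Let $\cP$ be the set of split primes in $[P,2P]$, and let $n=|\cP|\gg P/\log P$. Corollary \ref{pointwise} gives $\kappa$ such that
\begin{equation}\label{spread}
|f(x)|^2\ll\sum_{y\in S_p}|f(xy)|^2\qquad(p\in\cP),
\end{equation}
where $S_p$ is the union of the spheres of radius in $(0,\kappa]$ in $\sG(\Q_p)/\sG(\Z_p)$. For $p\ne q$ put $S_{p,q}=S_p\times S_q$. Let $S_{p,p}$ be the union of the spheres of radius in $(0,2\kappa]$. Each $S_{p,q}$ has $P^{O(1)}$ elements. The group $K_f$ acts on it with $O(1)$ orbits, through
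\[
\sG_{p,q}=\sG(\Z/\operatorname{lcm}(p,q)^h\Z)
\]
for a fixed $h$.

An \emph{edge} of type $(p,q)$ is a $\bG(\Q)$-orbit of triples $(g,y_1K_f,y_2K_f)$, with $g\in G$ and $y_1^{-1}y_2K_f\in S_{p,q}$. Each edge has a unique representative $(x,K_f,y)$ with $x\in\cF$. We denote it by $(x,y)$, and it joins $x$ to $xy\in X$. Exchanging $y_1$ and $y_2$ reverses an edge, and preserves the product of Haar and counting measure. Right translation of $g$ commutes with reversal, and is given by
\[
(x,y)a^t=(x_t,w(0,t)^{-1}y).
\]

Partition $\cF$ into $e^{O(s)}$ Borel \emph{cells} $I$, each contained in a ball $x_IB(\varrho)$. A point of $E$ may have many neighbours in $E$. The next lemma gets around this by orienting the edges. The letter $c$ will denote small positive constants that do not depend on $A$.

\begin{lemma}\label{marking}
There are sets $Y_{p,q}(I)\subset S_{p,q}$, of density $O(P^{-c})$ in each $K_f$-orbit, with the following property. Call $(x,y)$ \emph{marked} if $y\in Y_{p,q}(I)$, where $I$ is the cell of $x$. If an edge has both endpoints in $E$, then it or its reverse is marked.
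\end{lemma}

\begin{proof}
Let $E^+\subset E^{2\varrho}$ be the union of the balls $x_IB(\varrho)$ over the cells meeting $E$. Define an operator on $L^2(E^+)$ by
\[
\mathcal Qu(x)=1_{E^+}(x)\sum_O\frac1{|O|}\sum_{y\in O}\frac1{\vol B(4\varrho)}\int_{B(4\varrho)}u(xgy)\,dg,
\]
where $O$ runs over the $K_f$-orbits in $S_{p,q}$. By (M1) and $\vol E^+\le1/P$, we have $\|\mathcal Q\|\le\theta/2$ for some $\theta\ll P^{-c}$. The function $u=\sum_{j\ge0}\theta^{-j}\mathcal Q^j1_{E^+}$ satisfies $u\ge1_{E^+}$ and $\mathcal Qu\le\theta u$. For a cell $I$ meeting $E$, let $u_I\ge1$ be the essential infimum of $u$ on $x_IB(\varrho)$.

Put $y$ in $Y_{p,q}(I)$ if there is $x\in I\cap E$ such that $xy\in I'\cap E$ for a cell $I'$ with $u_{I'}\ge u_I$. The assertion about marking is then clear. For such a $y$ and any $z\in x_IB(\varrho)$, the ball $zyB(4\varrho)$ contains $x_{I'}B(\varrho)$. Hence
\[
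\theta u(z)\ge\mathcal Qu(z)\gg u_I\,|Y_{p,q}(I)\cap O|/|O|
\]
for almost all such $z$. Taking the essential infimum over $z$ gives the density bound.
\end{proof}

\subsection{Estimating returns}

Let $M$ be a large constant. A \emph{$0$-pattern} is a point of $\cT$. A \emph{$(k+1)$-pattern} is a union of two $k$-patterns $J_1$, $J_2$ satisfying
\[
\dist(J_1,J_2)\ge M(s+\diam J_1+\diam J_2).
\]

\begin{lemma}\label{patterns}
\begin{enumerate}[(i)]
\item A subset of $\cT$ containing no $k$-pattern has $O_{k,M}(s^r(\log R)^k)$ elements.
\item If a $(k+l)$-pattern is coloured red and blue, it contains a red $k$-pattern or a blue $l$-pattern.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $N_k(\ell)$ be the largest size of such a set inside a cube of side $\ell$. Then $N_0=0$, and $N_k(\ell)\ll s^r$ for $\ell\le20Ms$. For larger $\ell$, cut the cube into $O_M(1)$ cubes of side $\ell'=\ell/20M$. Suppose that the set has no $(k+1)$-pattern. Then any two small cubes in which it has a $k$-pattern are within $3M\ell'$ of each other, so all of them fit in a cube of side $\ell/2$. Thus $N_{k+1}(\ell)\le N_{k+1}(\ell/2)+O_M(N_k(\ell))$, and the claim follows by induction.

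(ii) This is clear if $kl=0$. Otherwise, suppose that there is no red $k$-pattern. By induction each half contains a blue $(l-1)$-pattern, and the union of these is a blue $l$-pattern.
\end{proof}

For a pattern $J$, let $Y_{p,q}(J,x)$ be the set of $y\in S_{p,q}$ such that $(x,y)a^t$ is marked for all $t\in J$. In the next lemma $x$ has law $\mu$. Independently of $x$, the pair $(p,q)$ is uniform either on the diagonal of $\cP^2$ or on its complement.

\begin{lemma}\label{empty}
There are $k$, $M$ and $c>0$, independent of $A$, such that for every $k$-pattern $J$ the probability that $Y_{p,q}(J,x)\ne\emptyset$ is $O(P^{-c})$.
\end{lemma}

\begin{proof}
Let $\beta(J)=\sum_O|Y_{p,q}(J,x)\cap O|/|O|$. Let $c_1>0$ be an exponent for which Lemma \ref{marking} and Proposition \ref{expansion} hold, and let $\delta$ be as in that proposition. Then $\beta(J)\ll P^{-c_1}$ for every pattern. Fix $k$ such that $P^{c_1k/2}>|S_{p,q}|$ for all $p,q$.

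Consider a pattern $J=J_1\cup J_2$ of level at most $k$. Choose $t_i\in J_i$, and put $\ell=|t_1-t_2|$. Writing $I_t$ for the cell of $x_t$, we have
\[
w(0,t_1)^{-1}Y_{p,q}(J,x)=Y_1\cap w(t_1,t_2)Y_2,\qquad Y_i=\bigcap_{t\in J_i}w(t_i,t)Y_{p,q}(I_t).
\]
Partition $X$ according to the values of $I_t$ and $w(t_i,t)$, for $t\in J_i$ and $i=1,2$. This partition does not depend on $p$ or $q$, and $Y_1$, $Y_2$ are constant on each part. The number of parts is
\[
\exp O_k(s+\diam J_1+\diam J_2)\le e^{\delta\ell/6}
\]
if $M$ is large. So the parts of measure less than $e^{-\delta\ell/3}$ have total measure at most $e^{-\delta\ell/6}\le1/P$.

On any other part, let $\nu$ be the conditional law of $w(t_1,t_2)$. Let $\|\nu\|_{p,q}$ be its largest operator norm in a nontrivial irreducible representation of $\sG_{p,q}$. Split $1_{Y_1}$ and $1_{Y_2}$ into constant and mean zero parts on each orbit. For fixed $p$ and $q$, this bounds the conditional expectation of $\beta(J)$ by
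\[
\beta(J_1)\beta(J_2)+\|\nu\|_{p,q}\sqrt{\beta(J_1)\beta(J_2)}\ll(P^{-c_1}+\|\nu\|_{p,q})\max_i\beta(J_i).
\]
Since $\ell\ge M\log P$, Proposition \ref{expansion} says that $\|\nu\|_{p,q}$ has mean $O(P^{-c_1})$. By Markov's inequality,
\[
\beta(J)\le P^{-c_1/2}\max_i\beta(J_i)
\]
with probability $1-O(P^{-c_1/2})$. Apply this to each of the $2^k-1$ unions that build a $k$-pattern. Outside an event of probability $O(P^{-c_1/2})$ we get $\beta(J)<1/|S_{p,q}|$, and so $\beta(J)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{returns}]
Take $k$, $M$, $c$ from Lemma \ref{empty}, with $c\le1$, and put $\eta=P^{-c/4}$. Call $(p,q)$ \emph{exceptional} for $x$ if $Y_{p,q}(J,x)\neq\emptyset$ for some $k$-pattern $J$. There are $R^{O(1)}$ such patterns. So for large $A$ this event has probability $O(\eta^2)$, both on and off the diagonal.

Call $p$ \emph{admissible} for $x$ if $(p,p)$ is not exceptional, and $(p,q)$ is exceptional for at most $\eta n$ primes $q$. By Markov's inequality, at least $n/2$ primes are admissible for all $x$ outside a set of measure $O(\eta)$.

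Fix a $2k$-pattern $J'$, and let $Z=\{x:xa^t\in E\text{ for all }t\in J'\}$. Suppose that an edge of type $(p,q)$ joins two points of $Z$. At each time in $J'$, its translate is marked in at least one direction. By Lemma \ref{patterns}(ii), one direction is marked throughout some $k$-pattern. Hence $(p,q)$ is exceptional for one of the two endpoints.

For $z\in X$, let $m(z)$ be the number of pairs $(p,y)$ such that $y\in S_p$, $zy\in Z$, and $p$ is admissible for $zy$. Two distinct pairs $(p,y)$ and $(q,y')$ give an edge of type $(p,q)$ from $zy$ to $zy'$. By admissibility $p\ne q$. Charge this edge to an endpoint for which its type is exceptional. No pair is charged more than $\eta n$ times, so $\binom{m(z)}2\le m(z)\eta n$. That is, $m(z)\le2\eta n+1$.

Now sum (\ref{spread}) over admissible $p$, integrate over $Z$, and reverse the edges. This gives
\[
n\big(\mu(Z)-O(\eta)\big)\ll\int_Xm(z)|f(z)|^2dz\le2\eta n+1,
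\]
so $\mu(Z)\ll\eta$. Sum over the $R^{O(1)}$ choices of $J'$, and take $A$ large. We find that $\{t\in\cT:xa^t\in E\}$ contains no $2k$-pattern, except for $x$ in a set of measure $O(R^{-r})$. Lemma \ref{patterns}(i) finishes the proof.
\end{proof}

\subsection{Conclusion}

We may assume that $\varphi$ is real, has mean zero, and satisfies $\|\varphi\|_{\Lip}\ll1$. After smoothing at scale $R^{-r}$, we may also assume that $\|\varphi\|_{C^l}\ll_lR^{rl}$. For $s\le R$ put
\[
\Sigma_s(x)=\sum_{t\in[0,s)^r\cap\Z^r}\varphi(xa^t).
\]

\begin{lemma}\label{moments}
For each $j\ge1$ we have $\int_X\Sigma_s^{2j}\,dx\ll_js^{rj}(\log R)^{2rj}$.
\end{lemma}

\begin{proof}
Consider the term indexed by $t_1,\dots,t_{2j}$. Let $B$ be large in terms of $j$, and put $\ell_i=B^i\log R$. Divide the $2j$ points into clusters by linking those at distance at most $\ell_i$. For some $1\le i\le2j$, the clusters for $\ell_i$ and $\ell_{i+1}$ coincide. They then have diameter at most $2j\ell_i$, and mutual distance at least $B\ell_i$.

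The product over a cluster is a translate of a function with $C^l$ norm $e^{O_{j,l}(\ell_i)}$. By (M2), the integral factors over the clusters with error $O(R^{-2rj})$. The main term vanishes if some cluster is a singleton. The number of tuples with no singleton cluster is $O(s^{rj}(\log R)^{2rj})$.
\end{proof}

Let $E_s=\{x:|\Sigma_s(x)|>R^\epsilon s^{r/2}\}$. Put $\varrho=\exp(-C_1(s+\log R))$ with $C_1$ large, and let $s_0\asymp R$ be a power of $2$ such that $\varrho\ge e^{-R}$ for $s\le s_0$. The Lipschitz constant of $\Sigma_s$ is $e^{O(s)}$, so $|\Sigma_s|>R^\epsilon s^{r/2}/2$ on $E_s^{4\varrho}$. Lemma \ref{moments} with large $j$ gives $\vol E_s^{4\varrho}\le R^{-A}$. Apply Proposition \ref{returns} to $E_s^{2\varrho}$, and use both inequalities in (\ref{transfer}). For all $s\le s_0$ and $t\in\cT$, we obtain
\begin{equation}\label{badcube}
\mu\{x:xa^t\in E_s\}\ll(s/R)^r(\log R)^{C+r}.
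\end{equation}

Call a dyadic subcube $t+[0,s)^r$ of $[0,s_0)^r$ \emph{bad} for $x$ if $xa^t\in E_s$, and \emph{good} otherwise. Cubes of side $1$ are good. By (\ref{badcube}), the $\mu$-expected number of bad cubes is $(\log R)^{O(1)}$. The maximal good cubes partition $[0,s_0)^r$, and each is either the whole cube or a child of a bad cube. Each contributes at most $R^{r/2+\epsilon}$ to $\Sigma_{s_0}(x)$. Therefore
\[
\int|\Sigma_{s_0}|\,d\mu\ll R^{r/2+2\epsilon}.
\]
Finally, (\ref{invariance}) gives $\mu(\varphi)=s_0^{-r}\mu(\Sigma_{s_0})+O(e^{-R})$. This proves Theorem \ref{main}.

\section{Expansion}\label{sec:exp}

Here we prove the spectral gap used in Lemma \ref{empty}, assuming Theorem \ref{NC}.

\subsection{Statement of main result}

We keep the notation $\cP$, $n$, $\sG_{p,q}$ and $\|\nu\|_{p,q}$ of Section \ref{sec:main}, for any $P\ge R^3$.

\begin{prop}\label{expansion}
There are $\delta,c,M_0>0$ with the following property. Let $t,t'\in\cT$ satisfy $\ell=|t-t'|\ge M_0\log P$. Let $Z\subset X$ satisfy $\mu(Z)\ge e^{-\delta\ell/3}$, and let $\nu$ be the law of $w(t,t')$ under $\mu$ conditioned on $Z$. Then the mean of $\|\nu\|_{p,q}$ is $O(P^{-c})$, both over the diagonal of $\cP^2$ and over its complement.
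\end{prop}

\subsection{Escape from algebraic subgroups}

The next lemma fixes $\delta$.

\begin{lemma}\label{escape}
There is $\delta>0$ such that, for every proper connected $\Q$-subgroup $\bL$, every $w_0\in\Gamma$, and all $t,t'\in\cT$,
\[
\mu\{x:w(t,t')\in w_0\bL(\Q)\}\ll e^{-\delta|t-t'|}.
\]
\end{lemma}

\begin{proof}
Put $\ell=|t-t'|$. Let $G_1$ be the simple factor of $G$ in which $\log a^{t'-t}$ has the largest component. If $\bL\ne1$, let $u'\in\bigwedge\g$ be a rational vector spanning the top exterior power of its Lie algebra. Then $\bL$ fixes $u'$. The group $G_1$ does not. Indeed, the stabilizer of $u'$ is defined over $\Q$, so if it contained $G_1$ it would be all of $\bG$, and $\bL$ would be normal. If $\bL=1$, take any $u'\in\g$ not fixed by $G_1$.

Replace $u'$ by a nonzero equivariant projection to an irreducible constituent $V$ of $\bigwedge\g_\C$ on which $G_1$ acts nontrivially. Put $u=w_0u'$. On the event in question,
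\[
a^{t'-t}x_{t'}^{-1}u'=x_t^{-1}u .
\]
This relation is symmetric in the two times, so we may assume that $\|u\|\le\|u'\|=1$. The operator $\log a^{t'-t}$ on $V$ is Hermitian and traceless, and has norm $\gg\ell$. So $a^{t'-t}$ has a unit eigenfunctional $\phi$ with eigenvalue at least $e^{c\ell}$, and we get $|\phi(x_{t'}^{-1}u')|\ll e^{-c\ell}$.

The polynomial $\Phi(g)=\phi(g^{-1}u')$ has bounded degree. By irreducibility and compactness, $\|\Phi\|\gg1$. The lemma now follows from Theorem \ref{NC} and (\ref{transfer}).
\end{proof}

\subsection{Background on finite groups}

A $\Lambda$-approximate subgroup is a symmetric set $B\ni1$ such that $B^2$ is covered by $\Lambda$ translates of $B$. We take $\Lambda\ge2$ and $p$ large.

\begin{enumerate}
\item[(E1)] Let $\nu$ be a symmetric probability measure on a finite group with $\|\nu*\nu\|_2\ge\|\nu\|_2/\Lambda$. Then there is a $\Lambda^{O(1)}$-approximate subgroup $B$ with $|B|\le\Lambda^{O(1)}\|\nu\|_2^{-2}$, and with $\nu(gB)\ge\Lambda^{-O(1)}$ for some $g$ \cite[\S1.4]{Ta}.

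\item[(E2)] A $\Lambda$-approximate subgroup that generates $\sG(\F_p)$ has size at most $\Lambda^{O(1)}$ or at least $\Lambda^{-O(1)}|\sG(\F_p)|$ \cite{BGT,PS}.

\item[(E3)] Suppose that every nontrivial representation of a finite group has dimension at least $D$. If a subset $B$ has density greater than $D^{-1/3}$, then $B^3$ is the whole group \cite{NP}.

\item[(E4)] Every proper subgroup of $\bG(\F_p)$ lies in the zero set of a polynomial of degree $O(1)$ that does not vanish on $\bG_{\F_p}$. This is a form of Nori's theorem \cite{No}; see \cite[\S2]{Br}.
\end{enumerate}

Nontrivial representations of $\sG(\Z/p^h\Z)$ have dimension at least $(p-1)/2$. Indeed, some root subgroup acts with a nontrivial character, and the orbit of that character under the torus has at least this size.

\begin{lemma}\label{BGlemma}
For $h\ge1$ and $\alpha>0$ there is $c>0$ such that the following holds for large $p$. Let $\nu$ be a probability measure on $\sG(\Z/p^h\Z)$ whose reduction mod $p$ gives mass at most $p^{-\alpha}$ to each coset of a proper subgroup. Then $\nu$ has norm at most $p^{-c}$ in every nontrivial irreducible representation.
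\end{lemma}

\begin{proof}
We first show that if a symmetric set $B\subset\sG(\Z/p^{j+1}\Z)$ containing $1$ surjects onto $\sG(\Z/p^j\Z)$, where $j\ge1$, then $B^{O(1)}$ is the whole group.

The reduction map does not split. To see this, let $g=1+U$ be a matrix of bounded size over $\Z_p$, with $U$ nilpotent and nonzero mod $p$. Then $g^p\equiv1+pU(1+UU')\pmod{p^2}$, where $U'$ is a polynomial in $U$. It follows that $g$ has order exactly $p^i$ mod $p^i$, for every $i$.

Hence a section with values in $B$ is not a homomorphism. So $B^3$ contains a nonzero element of the kernel $\operatorname{Lie}\sG(\F_p)$. Take commutators with lifts of the positive root elements $x_\gamma(1)$ for as long as a nonzero result is possible. After $O(1)$ steps we reach a nonzero highest root vector. Conjugating by the torus gives its multiples by squares, and taking differences gives the whole root line. Boundedly many conjugates of this line span the kernel, which proves the claim.

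We now follow \cite{BG}. Replace $\nu$ by its convolution with its reflection, so that it is symmetric. The hypothesis persists under convolution. Let $\epsilon>0$ be small. Among the first $O(1/\epsilon)$ repeated squares of $\nu$ there is one, $\nu'$, with $\|\nu'*\nu'\|_2\ge p^{-\epsilon}\|\nu'\|_2$. Let $B$ be given by (E1).

By the hypothesis, the reduction of $B$ generates $\sG(\F_p)$ and has at least $p^{\alpha-O(\epsilon)}$ elements. By (E2) and (E3), $B^3$ surjects onto $\sG(\F_p)$. By the claim, $B^{O_h(1)}=\sG(\Z/p^h\Z)$. Therefore
\[
|\sG(\Z/p^h\Z)|\,\|\nu'\|_2^2\le p^{O(\epsilon)}.
\]
By Plancherel's theorem and the dimension bound, $\nu'$ has norm at most $p^{-1/2+O(\epsilon)}$ in every nontrivial irreducible representation. As $\nu'$ is a bounded power of the self-adjoint $\nu$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{expansion}}

We first treat the diagonal, assuming only that $\mu(Z)\ge e^{-\delta\ell/2}$. By Lemma \ref{escape}, $\nu$ gives mass $O(1/P)$ to each coset of a proper connected $\Q$-subgroup. Let $m=\dim G$, sample $w_0,\dots,w_m$ independently from $\nu$, and put $g_i=w_0^{-1}w_i$. The Zariski closure of $\langle g_1,\dots,g_i\rangle$ is connected. While it is proper, its dimension rises at the next step with probability $1-O(1/P)$. So $g_1,\dots,g_m$ generate a Zariski dense subgroup with probability $1-O(1/P)$.

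Suppose that they do. Consider the space of polynomial functions on $\bG$ whose degree is at most the bound in (E4). The evaluations at words of length at most $j$ in the $g_i^{\pm1}$ span a subspace of its dual. This subspace grows strictly with $j$ until it is invariant, and then by density it is everything. Thus words of length $O(1)$ suffice. Some maximal minor of the evaluation matrix is then a nonzero integer of size $e^{O(R)}$. By (E4), the $g_i$ generate $\bG(\F_p)$ for every $p\in\cP$ not dividing this minor. This excludes only $O(R)$ primes.

Let $b_p$ be the largest mass that $\nu$ gives to a coset of a proper subgroup of $\sG(\F_p)$. With probability at least $b_p^{m+1}$ all the $w_i$ lie in that coset, and then the $g_i$ do not generate. Hence
\[
\frac1n\sum_{p\in\cP}b_p^{m+1}\ll\frac1P+\frac Rn\ll P^{-1/2}.
\]
So Lemma \ref{BGlemma} applies, with $\alpha=1/(4m+4)$, to all but a proportion $O(P^{-1/4})$ of the primes. This proves the diagonal case.

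Now fix $q$, and partition $Z$ into $P^{O(1)}$ parts according to $w(t,t')$ mod $q^h$. If $M_0$ is large, the parts of measure less than $e^{-\delta\ell/2}$ make up a proportion at most $1/P$ of $Z$. On each other part the second component of $w(t,t')$ in $\sG_{p,q}=\sG_{p,p}\times\sG_{q,q}$ is constant, and the diagonal case applies. By the triangle inequality, the largest norm of $\nu$ in an irreducible representation that is nontrivial on $\sG_{p,p}$ has mean $O(P^{-c})$ over $p\ne q$. Exchanging $p$ and $q$ handles the remaining representations.

\section{Non-concentration}\label{sec:NC}

This section deduces Theorem \ref{NC} from Proposition \ref{amplifier}. The flow plays no part in it.

\subsection{Notation and method of proof}

By translation we may take $\Omega=\cF$, and we may assume that $\Phi$ is real. Write $d\mu=|f|^2dx$. Let $W$ be the $\Q$-algebra spanned by $\bG(\Q)$ in the representation $(\Q\oplus\Q^N)^{\otimes D}$, and regard $\bG$ as a subvariety of $W$. Then $\Phi$ is a linear form on $W_\R$. It suffices to prove that $\mu(\cN(U,\varrho))\ll\varrho^\delta$ for every proper subspace $U\subset W_\R$, where
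\[
\cN(U,\varrho)=\{g\in\cF:\dist(g,U)\le\varrho\}.
\]

The \emph{height} of a rational subspace of $W$ is the covolume of its integral points. A \emph{configuration of size $(Q,\varrho)$} consists of a proper subspace $U\subset W_\R$ and a unital $\Q$-subalgebra $\cA\subset W$ such that
\begin{enumerate}[(a)]
\item $\mu(\cN(U,\varrho))\ge1/Q$;
\item $\cA$ has height at most $Q$;
\item $\dist(bu,U)\le\varrho\|b\|\|u\|$ for all $b\in\cA_\R$ and $u\in U$.
\end{enumerate}

\begin{prop}\label{increment}
There is $B$ with the following property. Given a configuration of size $(Q,\varrho)$ with $Q\ge B$ and $\varrho\le Q^{-B}$, there is one of size $(Q^B,\varrho^{1/3})$ in which either $\dim U$ is smaller, or $\dim U$ is the same and $\dim\cA$ is larger.
\end{prop}

This implies Theorem \ref{NC}. If $\mu(\cN(U,\varrho))\ge\varrho^\delta$, then $(U,\Q\cdot1)$ is a configuration of size $(\varrho^{-\delta},\varrho)$. For small $\delta$ and $\varrho$ we could apply the proposition more than $(\dim W)^2$ times, which is impossible.

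Fix a configuration as in the proposition. The intersection $\bN=\bG\cap\cA$ is a $\Q$-subgroup, and by B\'ezout's theorem it has $O(1)$ components. Let $\bL=\bN^0$. This subgroup is proper. Otherwise $\cA=W$, and (c) fails when $u\in U$ is within $\varrho$ of some $g\in\cF$ and $bg$ is a unit vector orthogonal to $U$.

\subsection{Good primes}

Call $p$ \emph{good} if $\bG$ and $\bL$ are split over $\Q_p$, the group $\bL(\Q_p)\cap K_p$ is hyperspecial, and the conclusion of Proposition \ref{amplifier} holds for this pair. The constants $\kappa$ and $C$ are to depend only on $\bG$ and $W$.

\begin{lemma}\label{good}
For each $B_1$ there are at least $Q^{B_1}$ good primes of size $Q^{O_{B_1}(1)}$.
\end{lemma}

\begin{proof}
We first show that $\bL$ lies in one of finitely many conjugacy classes over $\overline\Q$. This is true of its derived group, by \cite{Ri}. Let $\mathbf S$ be a maximal torus of the centralizer of the derived group, containing the connected centre of $\bL$. That centre is then $(\mathbf S\cap\cA)^0$. The span of $\mathbf S$ is a product of copies of $\overline\Q$, and so has only finitely many subalgebras. This proves the claim.

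Choose representatives $\bL_0$ of these classes over a fixed number field that splits them and $\bG$. For the appropriate one, the elements $y\in\bG$ with $y\bL_0y^{-1}=\bL$ are those satisfying $y\operatorname{Lie}(\bL_0)y^{-1}\subset\cA$. This condition consists of $O(1)$ equations of degree $O(1)$, with integral coefficients of size $Q^{O(1)}$. By \cite[Lemma 4.5]{Ma}, a soluble system of this kind has a solution whose coordinates are roots of integral polynomials of degree $O(1)$ with coefficients $Q^{O(1)}$. So we may take $y$ to have denominator $Q^{O(1)}$, and to lie in a Galois field of degree $O(1)$ and discriminant $Q^{O(1)}$ that contains the fixed field.

In such a field at least $x^{1/2}$ primes up to $x$ split completely, once $x$ exceeds a fixed power of $Q$ \cite{We,TZ}. Discard the small primes and those dividing the denominator of $y$. At the others, $\bL(\Q_p)$ is $K_p$-conjugate to $\bL_0(\Q_p)$, so Proposition \ref{amplifier} applies.
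\end{proof}

\subsection{Moving mass off a closed orbit}

Lift $f$ to $\widetilde X=\bL(\Q)\backslash\bG(\A)/K_f$. This space is a disjoint union of \emph{sheets} $\gamma^{-1}\cF$, indexed by $\gamma\in\bG(\Q)/\bL(\Q)$. Let $\cE\subset\widetilde X$ be the image of $\bL(\A)\cN(U,\varrho)$. It is relatively compact, and $\int_\cE|f|^2\ge1/Q$.

For good $p$, let $\cE_p$ consist of the points reached from $\cE$ by a sphere of radius at most $\kappa$ at $p$, and whose component at $p$ is not in $\bL(\Q_p)K_p$. The sets $\cE_p$ are pairwise disjoint.

\begin{lemma}\label{leak}
For good $p$ we have $\int_{\cE_p}|f|^2\gg\int_\cE|f|^2$.
\end{lemma}

\begin{proof}
Put $L=\bL(\Q_p)$, and let $K^p$ be the part of $K_f$ away from $p$. The group $L$ acts unitarily on $L^2(\bL(\Q)\backslash\bL(\A)\cN(U,\varrho)K^p/K^p)$, and the space of spherical vectors is $L^2(\cE)$. For $\tau\in\cH$, the compression $1_\cE\tau1_\cE$ is the action of the restriction $\tau|_L$.

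Decompose $\xi=1_\cE f$ as a direct integral over the unitary spherical representations $\sigma$ of $L$. Let $\theta$ be the Hecke character of $f$. For each $\sigma$, choose $\sum_\lambda c_\lambda(\sigma)\tau_\lambda$ as in Proposition \ref{amplifier}, measurably in $\sigma$. Let $\xi'$ be the projection of $\xi$ to a set of $\sigma$ on which the $c_\lambda$ are bounded. The $c_\lambda$ act on $\xi'$ as spectral multipliers, and we put
\[
\xi''=\sum_\lambda\tau_\lambda(c_\lambda\xi')\in L^2(\widetilde X).
\]
The three conclusions of Proposition \ref{amplifier} say that
\[
\langle\xi'',f\rangle=\|\xi'\|^2,\qquad1_\cE\xi''=0,\qquad\|\xi''\|\le C\|\xi'\|.
\]
So $\xi''$ is supported on $\cE_p$, and Cauchy--Schwarz gives $\|\xi'\|\le C\|1_{\cE_p}f\|$. Let $\xi'\to\xi$.
\end{proof}

\subsection{Proof of Proposition \ref{increment}}

We begin by locating the sets $\cE_p$. Suppose that $\gamma\in\bG(\Q)$ and $\gamma\bL(\A)$ meets $\cF K_f$. As $\bL$ has no $\Q$-characters, it fixes the Pl\"ucker vector of $\cA$, both under left multiplication and under conjugation. Computing heights adelically, we see that $\gamma\cA$ and $\gamma\cA\gamma^{-1}$ have height $O(Q)$. The subspace $\gamma\cA$ determines $\gamma\bN(\Q)$. So these $\gamma$ fall into $J\le Q^{O(1)}$ cosets $\gamma_j\bL(\Q)$. Choose $g_j\in\gamma_j\bL(\R)\cap\cF$.

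Each point of $\cE$ has the form $\gamma_j^{-1}\cdot g_jlg$, with $l\in\bL(\R)$ bounded and $g\in\cN(U,\varrho)$. By (c), $g_jlg$ is within $O(\varrho)$ of $g_jU$. It follows that each point of $\cE_p$ lies on the sheet of some $\eta\gamma_j$, at a point of
\begin{equation}\label{tube}
\cN(\eta g_jU,O(\varrho)),
\end{equation}
where $\eta\in\bG(\Q)$ is bounded in $G$ and has denominator $p^{O(1)}$.

Take $Q^{B_1}$ good primes as in Lemma \ref{good}. For $x\in\cF$, let $m(x)$ be the number of sheets on which $x$ belongs to one of the sets $\cE_p$. Then $m(x)\le Q^{O_{B_1}(1)}$, while Lemma \ref{leak} gives $\int m\,d\mu\gg Q^{B_1-1}$. Fix a large $B_1$. We find that $m(x)>J[\bN:\bL]$ on a set of measure $Q^{-O(1)}$.

At such a point, two of the sheets have the same $j$ and lie in different cosets of $\bN(\Q)$. By the pigeonhole principle, there are $j$, $\eta$ and $\eta'$ with $\eta\gamma_j\bN(\Q)\neq\eta'\gamma_j\bN(\Q)$, whose tubes (\ref{tube}) meet in a set of measure $Q^{-O(1)}$. Put
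\[
U'=\eta g_jU,\qquad\cA'=(\eta\gamma_j)\cA(\eta\gamma_j)^{-1},\qquad\zeta=\eta'\eta^{-1}.
\]
The two tubes surround $U'$ and $\zeta U'$. The element $\zeta$ is bounded, has denominator $Q^{O(1)}$, and does not lie in $\cA'$. The algebra $\cA'$ has height $Q^{O(1)}$. Moreover, $\cA'_\R$ is the conjugate of $\cA_\R$ by the bounded element $\eta g_j$. So $(U',\cA')$ satisfies (c) with $O(\varrho)$ in place of $\varrho$.

Suppose that some unit vector of $U'$ is at distance at least $\varrho^{1/2}$ from $\zeta U'$. Then there is a linear form of norm one that vanishes on $\zeta U'$ and has norm at least $\varrho^{1/2}$ on $U'$. The intersection of the tubes lies within $O(\varrho^{1/2})$ of the kernel of this form in $U'$. This kernel and the algebra $\Q\cdot1$ form the required configuration.

Otherwise $\dist(\zeta u,U')\ll\varrho^{1/2}\|u\|$ for all $u\in U'$. Let $\cA''$ be the algebra generated by $\cA'$ and $\zeta$. By Minkowski's theorem, $\cA'$ has a basis of integral elements of norm $Q^{O(1)}$. Products of $O(1)$ of these and of an integral multiple of $\zeta$ give a basis of $\cA''$. Its members are integral, have norm $Q^{O(1)}$, and preserve $U'$ up to $Q^{O(1)}\varrho^{1/2}$. Hence $\cA''$ has height $Q^{O(1)}$, and (c) holds with $Q^{O(1)}\varrho^{1/2}\le\varrho^{1/3}$. So $(U',\cA'')$ is the required configuration.

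\section{Constructing an amplifier}\label{sec:amp}

This section is purely local. In it, $\lambda$ always denotes a cocharacter.

\subsection{Notation and statement of main result}

Fix a split semisimple group $\bG$ over a number field, a proper split connected reductive subgroup $\bL$, and split maximal tori $\bT_L\subset\bT$. Let $W$ now be the Weyl group of $\bG$. We work at a place of degree one above a large prime $p$. Put $L=\bL(\Q_p)$, and let $\cH$ be the spherical Hecke algebra of $\bG(\Q_p)$.

Let $\theta$ be a character of $\cH$ with $\theta(\tau^*)=\overline{\theta(\tau)}$, and let $\sigma$ be an irreducible unitary spherical representation of $L$. Let $\omega(\tau)$ be the eigenvalue of $\tau|_L$ on the spherical vector of $\sigma$. This is a matrix coefficient of the unitary induction of $\sigma$ to $\bG(\Q_p)$. Hence $\omega$ is a positive functional with $\omega(1)=1$. Put $\|\tau\|_\omega=\omega(\tau^*\tau)^{1/2}$.

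\begin{prop}\label{amplifier}
There are $\kappa$ and $C$ such that, for all large $p$ and all $\theta$ and $\sigma$, some $\tau\in\cH^{\le\kappa}$ satisfies
\[
\theta(\tau)=1,\qquad\omega(\tau)=0,\qquad\|\tau\|_\omega\le C .
\]
\end{prop}

When $\bL=1$ we have $\omega(\tau)=\tau(1)$ and $\|\tau\|_\omega=\|\tau\|_2$. Cauchy--Schwarz then gives the following familiar inequality; compare \cite{SV2} and \cite[\S6]{Ma}.

\begin{cor}\label{pointwise}
An eigenfunction $f$ of $\cH$ with character $\theta$ satisfies $|f(x)|^2\le C^2\sum_y|f(xy)|^2$, where $y$ runs over the spheres of radius in $(0,\kappa]$.
\end{cor}

\subsection{Background on the spherical transform}

Let $\zeta$ and $z$ be the Satake parameters of $\theta$ and $\sigma$, regarded as characters of $X_*(\bT)$ and $X_*(\bT_L)$. We choose them to have absolute value at least $1$ on positive coroots. Write $\lambda^*=-w_0\lambda$. The condition on $\theta$ gives $|\zeta^{\lambda^*}|=|\zeta^\lambda|$.

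Let $\chi_\lambda$ be the Weyl character of the dual group. By \cite{Ka}, the Satake transform of $\tau_\lambda$ is $\chi_\lambda+\sum_{\lambda'<\lambda}O_\lambda(1/p)\chi_{\lambda'}$. Consequently
\begin{equation}\label{satake}
\theta(\tau_\lambda)=\chi_\lambda(\zeta)+O_\lambda(|\zeta^\lambda|/p),\qquad\tau_\lambda^*\tau_\lambda=\sum_{\lambda'\le\lambda+\lambda^*}O_\lambda(1)\tau_{\lambda'} .
\end{equation}
Next we compare the two Cartan decompositions, as in \cite[Prop.~5.2]{Ma}. This gives
\begin{equation}\label{restriction}
\omega(\tau_\lambda)=\sum_{\lambda'}p^{\langle\rho_L,\lambda'\rangle-\langle\rho,\lambda\rangle}\big(\chi^L_{\lambda'}(z)+O_\lambda(|z^{\lambda'}|/p)\big),
\end{equation}
where $\lambda'$ runs over the $L$-dominant elements of $W\lambda\cap X_*(\bT_L)$.

We need one fact about the unitary dual. It is known (see \cite{BC} for real parameters), and we include the deformation argument.

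\begin{lemma}\label{FPP}
We have $|z^{\beta^\vee}|\le p$ for every simple root $\beta$ of $L$.
\end{lemma}

\begin{proof}
Suppose not. Let $M$ be the proper standard Levi subgroup whose simple roots satisfy the inequality. Let $\eta$ be the sum of the positive roots outside $M$, and put $z_t=zp^{t\eta}$ for $t\ge0$.

By unitarity, $wz=\overline z^{-1}$ for some $w$ in the Weyl group of $L$. Then $w=w_0w'$ with $w'$ fixing $|z|$, and $-w_0$ preserves $|z|$. It follows that $w\eta=-\eta$. So the spherical representation $\sigma_t$ with parameter $z_t$ is Hermitian for every $t$.

Every positive root $\alpha$ outside $M$ has $|z_t^{\alpha^\vee}|>p$. Therefore the intertwining operator between the representations induced from the two opposite parabolics with Levi $M$ is an isomorphism \cite[\S3]{Ca}. Apply this to the spherical representation of $M$ with parameter $z_t$. By the Langlands classification the image is $\sigma_t$, so $\sigma_t$ is fully induced from a twist of a fixed representation of $M$. In particular, the dimension of its space of Iwahori-fixed vectors does not depend on $t$.

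The spherical function defines a Hermitian form on the functions in $C_c(L)$ that are left Iwahori-invariant and right spherical. This form is continuous in $t$, and its rank is the constant dimension just found. As it is positive semidefinite at $t=0$, it is so for all $t$. The Iwahori--Hecke algebra is generated by unitary elements and by self-adjoint elements satisfying fixed quadratic relations. So each of its elements has bounded norm on all unitary modules. This contradicts the fact that $z_t$ is unbounded.
\end{proof}

\subsection{Proof of Proposition \ref{amplifier}}

Suppose that the proposition is false. Subtracting $\omega(\tau)$ from $\tau$ does not increase $\|\tau\|_\omega$. So there is a sequence of $(p,\theta,\sigma)$ with $p\to\infty$ along which
\begin{equation}\label{close}
\theta(\tau_\lambda)-\omega(\tau_\lambda)=o(\|\tau_\lambda\|_\omega)
\end{equation}
for every dominant $\lambda$. We shall pass to subsequences freely.

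\medskip\noindent
$\bullet$ {\bf Limits of characters.} For dominant $\lambda$, the ratio $\chi_\lambda(\zeta)/\zeta^\lambda$ is a polynomial in the numbers $\zeta^{-\alpha^\vee}$, with $\alpha$ simple. These lie in the unit disc, and we may assume that they converge. Let $I$ be the set of simple roots for which the limit is nonzero. Then
\[
\chi_\lambda(\zeta)/\zeta^\lambda\to\Psi(\lambda),
\]
where $\Psi(\lambda)$ is the Weyl character of the Levi subgroup with simple roots $I$, divided by its highest weight and evaluated at a fixed point.

Weyl's formula extends $\Psi$ to an \emph{exponential polynomial} on $X_*(\bT)$, that is, a finite sum of products of polynomials and characters. It satisfies
\begin{enumerate}[(i)]
\item $\Psi(\lambda)=1$ if $\lambda$ is orthogonal to $I$;
\item $\Psi(\lambda)=0$ if $\langle\gamma,\lambda\rangle=-\hgt\gamma$ for some positive root $\gamma$ in the span of $I$.
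\end{enumerate}
Define $I_L$ and $\Psi_L$ from $z$ in the same way. An exponential polynomial that vanishes at $k\lambda$ for all $k\ge1$ also vanishes at $0$. One that vanishes at all regular dominant $\lambda$ is zero.

\medskip\noindent
$\bullet$ {\bf The size of $\omega$.} Let $\Lambda\ge1$ be the least number such that
\begin{equation}\label{Lambda}
p^{\langle\rho_L,w\lambda\rangle-\langle\rho,\lambda\rangle}|z^{w\lambda}|\le B(\lambda):=\Lambda^{\langle\rho,\lambda\rangle}|\zeta^\lambda|
\end{equation}
whenever $\lambda$ is dominant, $w\in W$, and $w\lambda\in X_*(\bT_L)$ is $L$-dominant. For each $w$ these $\lambda$ form a finitely generated monoid, on which both sides are multiplicative. So it is enough to test (\ref{Lambda}) on a fixed finite set. The function $B$ increases in the dominance order, and $B(\lambda^*)=B(\lambda)$. By (\ref{satake}) and (\ref{restriction}), we have $\omega(\tau_\lambda)\ll_\lambda B(\lambda)$, and hence $\|\tau_\lambda\|_\omega\ll_\lambda B(\lambda)$.

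Suppose that $\Lambda\to\infty$. We may assume that equality holds in (\ref{Lambda}) for a fixed $w$ and a fixed $\lambda\ne0$. By (\ref{restriction}), for $k\ge1$,
\[
\omega(\tau_{k\lambda})/B(k\lambda)\to\sum_{\lambda'}c_{\lambda'}^k\Psi_L(k\lambda'),
\]
where the sum is over a nonempty set of $\lambda'$ and each $c_{\lambda'}\ne0$. At $k=0$ the right side is a positive integer, so it is nonzero for some $k\ge1$. But $\theta(\tau_{k\lambda})=o(B(k\lambda))$, which contradicts (\ref{close}). Therefore $\Lambda$ is bounded, and (\ref{close}) becomes
\begin{equation}\label{limit}
\omega(\tau_\lambda)/\zeta^\lambda\to\Psi(\lambda)\qquad(\lambda\text{ dominant}).
\end{equation}

\medskip\noindent
$\bullet$ {\bf Subgroups of lower rank.} If $\bT_L\ne\bT$, choose a dominant $\lambda\notin WX_*(\bT_L)$. Then $\omega(\tau_{k\lambda})=0$, and so $\Psi(k\lambda)=0$, for all $k\ge1$. This contradicts $\Psi(0)=1$.

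\medskip\noindent
$\bullet$ {\bf Subgroups of equal rank.} Suppose that $\bT_L=\bT$. For regular $\lambda$, the terms of (\ref{restriction}) are $\lambda'=w\lambda$, with $w$ in a fixed subset of $W$. For each such $w$, consider the character
\[
\lambda\mapsto p^{\langle\rho_L,w\lambda\rangle-\langle\rho,\lambda\rangle}z^{w\lambda}/\zeta^\lambda .
\]
It stays bounded at each dominant $\lambda$. So we may assume that it either tends to $0$ at all regular dominant $\lambda$, or converges to a character $c_w$ of $X_*(\bT)$. By (\ref{limit}), we have $\Psi(\lambda)=\sum_wc_w(\lambda)\Psi_L(w\lambda)$ for all $\lambda$, the sum being over the $w$ of the second kind. Putting $\lambda=0$ shows that there is exactly one term.

After changing the positive system of $\bG$, we may assume that this term has $w=1$. The positive roots of $\bL$ are then positive for $\bG$, and for all $\lambda\in X_*(\bT)$,
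\begin{equation}\label{match}
\Psi(\lambda)=c_1(\lambda)\Psi_L(\lambda),\qquad|z^\lambda|\asymp_\lambda p^{\langle\rho-\rho_L,\lambda\rangle}|\zeta^\lambda| .
\end{equation}

Suppose that every simple root of $\bL$ is simple for $\bG$. Then some dominant $\lambda\ne0$ is central in $\bL$. Unitarity gives $|z^\lambda|=1$, which contradicts (\ref{match}). So some simple root $\beta_0$ of $\bL$ is not simple for $\bG$.

For any simple root $\beta$ of $\bL$, (\ref{match}) gives
\[
|z^{\beta^\vee}|\asymp p^{\hgt(\beta^\vee)-1}|\zeta^{\beta^\vee}| .
\]
This shows that $I_L\subset I$. With Lemma \ref{FPP}, it also shows that $\beta_0^\vee=\alpha_1^\vee+\alpha_2^\vee$ for two adjacent roots $\alpha_1,\alpha_2\in I$. These are not both roots of $\bL$, so we may assume that $\alpha_1$ is not. If they have the same length then neither is, because the reflection in $\alpha_2$ sends $\beta_0$ to $\alpha_1$.

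Let $I_0$ be the component of $I$ containing $\alpha_1$ and $\alpha_2$. Let $\varpi_1$ and $\varpi_2$ be the corresponding fundamental coweights of the root system $I_0$. We choose $\lambda$ in the coroot lattice of $I_0$, and a positive root $\gamma$, as follows.

\begin{itemize}
\item[--] Suppose that $I_0$ is not of type $A$. The order $e$ of $\varpi_1$ modulo the coroot lattice is then at most $|I_0|$. Take $\lambda=-e\varpi_1$, and let $\gamma$ be the sum of a connected set of $e$ roots of $I_0$ containing $\alpha_1$.

\item[--] Suppose that $I_0$ is of type $A$. Then $\varpi_1-\varpi_2$ generates the coweights modulo the coroots. Take $\lambda=-2\varpi_1+b(\varpi_1-\varpi_2)$ for a suitable $b\in\Z$, and $\gamma=\alpha_1+\alpha_2$.
\end{itemize}

In both cases $\lambda$ is orthogonal to $I_L$, and $\langle\gamma,\lambda\rangle=-\hgt\gamma$. By (i) and (ii), $\Psi_L(\lambda)=1$ and $\Psi(\lambda)=0$. This contradicts (\ref{match}), and completes the proof.

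\end{document}
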